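\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\GR}{\mathrm{Gr}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

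\title[Weight filtrations and $L^2$ norms]
{Weight filtrations and $L^2$ norms for non-isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the weight filtration on the cohomology of the Milnor fiber of any
complex polynomial is the filtration by growth of $L^2$ norms in the Euclidean
metric. This holds in every degree and for every eigenvalue of the monodromy.
It follows from a local form of Schmid's norm estimates. As applications, we show
that the weight filtration is invariant under bi-Lipschitz right equivalence, and
we determine when it equals the monodromy filtration in the middle degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The weights on the cohomology of the Milnor fiber of an isolated hypersurface
singularity record the sizes of the Jordan blocks of the monodromy. For a
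non-isolated singularity this interpretation fails. In this paper we give one
that is valid for all singularities of polynomials: the weight of a class measures
the least energy of a differential form representing it.

Let $f\in\CC[x_1,\dots,x_n]$ $(n\geq 2)$ be a non-constant polynomial with
$f(0)=0$, and let $F_{f,0}$ be its Milnor fiber at $0$. Each group
$H^j(F_{f,0};\QQ)$ carries a mixed Hodge structure \cite{St,Na,MHM}, whose weight
filtration we denote by $W_\bullet$. For $f=x_1\cdots x_n$ the monodromy is
trivial, while $H^j(F_{f,0};\QQ)$ has weight $2j$. Thus the monodromy on
cohomology does not account for the weights.

T.~Saito \cite[Section~1]{TS} pointed out the problem of finding the geometric
meaning of $W_\bullet$ in the non-isolated case. For $f$ non-degenerate with respect
to its Newton polyhedron, and for eigenvalues $\lambda$ outside an explicit finite
set $R_f$, he proved that the $\lambda$-part of the reduced cohomology lies in
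degree $n-1$ and that $W_\bullet$ is the monodromy filtration there. For general $f$,
Nicaise \cite{Ni} identified the lowest piece $W_0$ with the cohomology of a
Berkovich space. Our result describes all of $W_\bullet$, with no condition on $f$,
$j$ or $\lambda$.

For a cohomology class $c$ of a Riemannian manifold $Y$, set
\[
\|c\|_Y^2:=\inf\Bigl\{\int_Y|\omega|^2\,\dd\mathrm{vol}\ \Bigm|\
\dd\omega=0,\ [\omega]=c\Bigr\}.
\]
We give $F(r,t):=B(0,r)\cap f^{-1}(t)$ the metric induced from $\CC^n$. For a
large integer $k$ and small $r>0$, the manifold $F(r,r^k)$ represents
$F_{f,0}$. We write $A\asymp B$ if $A/B$ stays between two positive constants.

\begin{thm}[see Theorem~\ref{main}]\label{intro1}
Fix a sufficiently large integer $k$. If $c\in H^j(F_{f,0};\CC)$ lies in $W_w$
but not in $W_{w-1}$, then
\[
\|c\|^2_{F(r,r^k)}\asymp r^{2(n-1-j)}\,|\log r|^{\,w-j}\qquad(r\to+0).
\]
\end{thm}

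The model for this statement is Schmid's theorem \cite[Theorem~6.6]{Sch}. In a
degenerating family of projective manifolds, it identifies the monodromy
filtration with the filtration by growth of Hodge norms. A Milnor fiber is not
compact and its cohomology is not pure, so that theorem does not apply to it. We
show that Schmid's estimates nevertheless localize. Let $Y_s$ be an algebraic
family of smooth varieties with an arbitrary special fiber $Y_0$, and let
$M_\bullet\psi$ be the monodromy filtration of its nearby cycle complex $\psi$.

\begin{thm}[see Theorem~\ref{local}]\label{intro2}
Let $K\subset Y_0$ be a compact subanalytic set and $0\neq c\in H^j(K;\psi)$. Let
$l$ be the least integer such that $c$ comes from $H^j(K;M_l\psi)$. Then for every
sufficiently small ambient neighborhood $U$ of $K$ we have
\[
\|c\|^2_{Y_s\cap U}\asymp|\log s|^{\,l}\qquad(s\to+0).
\]
\end{thm}

For a projective family and $K=Y_0$ this is Schmid's estimate.
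Theorem~\ref{intro1} is obtained from the family that magnifies $F(r,r^k)$ to unit
size. Since it involves the Milnor fibers only through their metrics, it has the
following consequence.

\begin{cor}[see Corollary~\ref{lip}]
A bi-Lipschitz right equivalence between two polynomial germs preserves the weight
filtrations on the cohomology groups of their Milnor fibers.
\end{cor}

In the middle degree we also find the exact range of validity of the conclusion
of \cite[Theorem~1.3]{TS}. A subscript $\lambda$ denotes the generalized eigenspace
of the monodromy.

\begin{cor}[see Corollary~\ref{crit}]
For any $f$ and $\lambda$, the filtration $W_\bullet$ on
$H^{n-1}(F_{f,0};\CC)_\lambda$ is the monodromy filtration centered at $n-1$ if and
only if the $L^2$ Gram determinant of a fixed basis stays bounded. This holds if
and only if $H^{n-1}_c(F_{f,0};\CC)_\lambda\to H^{n-1}(F_{f,0};\CC)_\lambda$ is
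bijective.
\end{cor}

To prove Theorem~\ref{intro2} we form the complex of sheaves of families of forms
whose $L^2$ norms stay bounded as $s\to+0$. Mostowski's Lipschitz stratifications
\cite{Mo} show that it is weakly constructible. The estimate of
Donnelly--Fefferman \cite{DF} and Gromov \cite{Gr} shows that it is perverse. It is
then determined by one twisted global cohomology group, which Schmid's theorem
computes.

The comparison of $L^2$ sheaves with perverse sheaves goes back to
Cheeger--Goresky--MacPherson \cite{CGM}, and the use of the Donnelly--Fefferman
estimate for this purpose to Ohsawa \cite{Oh}. Those works concern one singular
variety. For degenerations with the induced metric, logarithmic asymptotics of the
small eigenvalues of the Laplacian on functions were obtained by Dai--Yoshikawa
\cite{DY} and Cao \cite{Ca}. Our proof uses a projective compactification, so we
treat polynomials rather than convergent power series.

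\section{Milnor fibration and nearby cycles}\label{prelim}

Let $f$ be as in the introduction and set $V:=f^{-1}(0)$. We will use Whitney's
lemma: if $S$ is a stratum of a complex analytic set and $x\in S$ tends to $0$, then
the angle between the vector $x$ and $T_xS$ tends to $0$.

\begin{lem}\label{trans}
For every small $r_0>0$ there is an integer $k_0\geq\mathrm{mult}_0f$ with the
following property. If $|x|\leq r_0$ and $0<|f(x)|\leq|x|^{k_0}$, then the
orthogonal projection of $x$ to $\ker\dd f(x)$ has length at least $|x|/2$.
\end{lem}

\begin{proof}
Choose a stratification of $V$ satisfying Thom's condition $a_f$ \cite{HL}. Take
$r_0<1$ so small that $\dd f\neq0$ on $\ov{B}(0,r_0)\setminus V$, and that the
projection of any $x\in V\cap\ov{B}(0,r_0)$ to the tangent space of its stratum has
length at least $3|x|/4$. Let $E$ be the semialgebraic set of
$x\in\ov{B}(0,r_0)\setminus V$ whose projection to $\ker\dd f(x)$ is shorter than
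$|x|/2$. By the condition $a_f$ we have $\ov{E}\cap V\subset\{0\}$. The
{\L}ojasiewicz inequality on $\ov{E}$ gives $|f(x)|>|x|^{k_0}$ on $E$ for large
$k_0$.
\end{proof}

We fix a Milnor radius $r_0$ and an integer $k_0$ as in the lemma. For
$0<t\leq r^{k_0}$ and $r\leq r_0$, the function $|x|^2$ has no critical point on
$f^{-1}(t)\cap\{r\leq|x|\leq r_0\}$. Hence, for $t$ small,
\begin{equation}\label{small}
H^j(F_{f,0};\CC)=H^j(F(r_0,t);\CC)\xrightarrow{\ \sim\ }H^j(F(r,t);\CC).
\end{equation}
Classes for different $t>0$ are identified by parallel transport along the positive
real axis.

\begin{defi}
Let $X$ be either an affine space with the Euclidean metric or a smooth projective
variety with a Fubini--Study metric. A \textit{degeneration of dimension $d$ in
$X$} is a reduced closed algebraic subset $\cY\subset X\times\CC$ of pure dimension
$d+1$ such that the projection $s\colon\cY\to\CC$ is non-constant on each component
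and smooth over a punctured disc around $0$. Its fibers $Y_s\subset X$ carry the
induced metrics.
\end{defi}

We regard $\psi:=\psi_s(\CC_\cY)$ as a complex on $X$. The logarithm $N$ of the
unipotent part of the monodromy acts on the perverse sheaf $\psi[d]$. Its
\textit{monodromy filtration} is the unique finite increasing filtration
$M_\bullet$ by perverse subsheaves such that $NM_l\subset M_{l-2}$ and
$N^l\colon\GR^M_l\simeq\GR^M_{-l}$ for $l\geq0$. We write $M_l\psi$ for $M_l[-d]$.
For a compact set $K\subset X$ we put
\[
M_lH^j(K;\psi):=\mathrm{Im}\bigl(H^j(K;M_l\psi)\to H^j(K;\psi)\bigr).
\]
We need the following known facts.

\begin{enumerate}
\item[(N1)] The perverse sheaf $\psi[d]$ underlies a mixed Hodge module with
$W_{d+l}=M_l$. This structure is compatible with proper direct images and is
unchanged by the base change $s\mapsto s^k$ \cite{MHP,MHM}. For the graph of $f$,
the stalk at $0$ gives the mixed Hodge structure of $H^j(F_{f,0};\QQ)$.

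\item[(N2)] Let $\cZ$ be an analytic subset of a neighborhood of $X\times\{0\}$ in
$X\times\CC$, with no component inside $\{s=0\}$. The limits as $s\to0$ of covectors
conormal to the smooth parts of its fibers form a closed conic analytic Lagrangian
subset of $T^*X$ \cite{HMS}. For $\cZ=\cY$ this set is the microsupport
$\MS(\psi)$ \cite{Gi,BMM}.
\end{enumerate}

\section{Local norm estimates}

Fix a degeneration $\cY$ of dimension $d$ in $X$. In this section, families are
indexed by small real $s>0$, and $L:=|\log s|$. Differentials of $L^2$ forms are
taken in the sense of currents. This does not affect $\|c\|_Y$, since a minimizing
$L^2$ representative is harmonic and hence smooth.

\subsection{The complex of bounded forms}

Let $\cE$ be the complex of sheaves on $X$ associated with
\[
U\longmapsto\varinjlim_{\delta\to0}
\{\text{smooth forms on }\cY\cap(U\times(0,\delta))\}.
\]
If $U$ is a small ball and $\delta$ is small, then $\cY$ is a fibration over
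$0<|s|<\delta$ inside $U\times\CC$, by the Milnor--L\^e theorem. Therefore
$\psi\simeq\cE$. A class $c\in H^j(K;\psi)$ thus defines classes in
$H^j(Y_s\cap U;\CC)$, again denoted by $c$, for small neighborhoods $U$ of $K$ and
small $s$.

\begin{thm}\label{local}
Let $K\subset X$ be a compact subanalytic set. Choose a basis $(c_i)$ of
$H^j(K;\psi)$ and integers $l_i$ such that the $c_i$ with $l_i\leq l$ span
$M_lH^j(K;\psi)$ for each $l$. Then for every sufficiently small open neighborhood
$U$ of $K$ we have
\[
\Bigl\|\sum_i\alpha_ic_i\Bigr\|^2_{Y_s\cap U}\asymp\sum_i|\alpha_i|^2L^{l_i}
\qquad(s\to+0),
\]
uniformly in the coefficients $\alpha_i\in\CC$.
\end{thm}

For an open set $U\subset X$, let $A^j(U)$ be the space of germs at $s=+0$ of
families $(\omega_s)$, where $\omega_s$ is a $j$-form on $Y_s\cap U$ such that
$\omega_s$ and $\dd\omega_s$ are locally $L^2$. No regularity in $s$ is required. Let
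$B^j(U)$ be the subspace on which the $L^2$ norms of $\omega_s$ and $\dd\omega_s$
over each compact subset of $U$ are $O(1)$. We denote the associated complexes of
sheaves by $\cB\subset\cA$.

Their terms are modules over $C^\infty_X$, and so they are soft. By a partition of
unity, a section over a compact set $K$ is a single family defined on some
neighborhood of $K$.

Let $\KK$ be the $\CC$-vector space of germs at $s=+0$ of arbitrary complex valued
functions, and set
\[
\KK_l:=\{\alpha\in\KK\mid\alpha(s)=O(L^{-l/2})\}.
\]
Restriction to the fibers defines a morphism $\cE\otimes_\CC\KK\to\cA$. Locally
$L^2$ forms compute de Rham cohomology, so for a small ball $U$ the cohomology of
$A^\bullet(U)$ is $H^\bullet(Y_s\cap U;\CC)\otimes\KK$. Hence
\begin{equation}\label{A}
\cA\simeq\psi\otimes\KK.
\end{equation}

We use weakly constructible complexes in the sense of \cite{KS}, whose stalks may
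have infinite dimension. The perverse t-structure and Artin's vanishing theorem
are valid for them (see \cite[Section~10.3]{KS} and \cite[Chapter~6]{Sc2}).
Theorem~\ref{local} will follow from the next proposition.

\begin{prop}\label{lattice}
The complex $\cB[d]$ is a weakly constructible perverse subsheaf of
$\cA[d]\simeq\psi[d]\otimes\KK$. It coincides with
\[
\cP:=\sum_{l}M_l\psi[d]\otimes\KK_l.
\]
\end{prop}

This assertion is local on $Y_0$. It is also independent of the embedding of
$\cY$. Indeed, the coordinates of one embedding are locally holomorphic functions
of $s$ and the coordinates of another, so the induced metrics on the fibers are
locally uniformly equivalent.

An affine degeneration is an open subset of a projective one. To see this, take its
projective closure and blow up an ideal supported at infinity that resolves the
generic fiber. In the proof of Proposition~\ref{lattice} we may therefore assume
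$X=\PP^m$.

\subsection{Constructibility}

We use Lipschitz stratifications in the following form. It is the extension
property of \cite[Proposition~1.5]{Pa}, applied to the field that equals $v$ at $q$
and vanishes on $Z^{i-1}$.

\begin{thm}[Mostowski \cite{Mo}, Parusi\'nski \cite{Pa}]\label{most}
A complex analytic germ $(Z,0)$ of pure dimension $e$ has a filtration
$Z=Z^e\supset\dots\supset Z^0\supset Z^{-1}=\emptyset$ by closed analytic subsets
with the following properties. Each $Z^i\setminus Z^{i-1}$ is empty or smooth of
dimension $i$. There is $C>0$ such that, for $q\in Z^i\setminus Z^{i-1}$ near $0$,
every $v\in T_qZ^i$ extends to a vector field on $Z$ which is tangent to all strata
and has Lipschitz constant at most $C|v|/\min\{1,\dist(q,Z^{i-1})\}$.
\end{thm}

We work in a chart $\CC^m\subset\PP^m$ and identify complex covectors with their
real parts.

\begin{lem}\label{fields}
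There is a closed conic analytic Lagrangian set $\Lambda\subset T^*\CC^m$ with the
following property. For $y_0\in Y_0$ and $(y_0,\eta)\notin\Lambda$, there are
$\delta,\kappa>0$ and, for all small $s$, tangent vector fields $\xi_s$ on
$Y_s\cap B(y_0,\delta)$ with uniformly bounded Lipschitz constants such that
\[
|\xi_s|\leq2,\qquad\eta(\xi_s)\leq-\kappa/2.
\]
\end{lem}

\begin{proof}
Let $Z\subset\CC\times\CC^m$ be the closure of
$\{(s,sy)\mid s\in\CC^*,\ y\in Y_s\}$, and apply Theorem~\ref{most} to $(Z,0)$. Let
$\cZ^i$ be the closure of $\{(y,s)\mid s\neq0,\ (s,sy)\in Z^i\}$. It is analytic
near $\CC^m\times\{0\}$. Let $S^i$ be its fiber over $s=0$, so that $S^{d+1}=Y_0$ in
our chart and $S^0=\emptyset$. Let $\Lambda$ be the union of the Lagrangian sets
attached to the $\cZ^i$ by (N2).

Given $(y_0,\eta)$, choose $i$ with $y_0\in S^i\setminus S^{i-1}$. The function $s$
is open on $\cZ^i$, so there are points $(y_s,s)\in\cZ^i$ with $y_s\to y_0$ as
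$s\to+0$. Put $q_s:=(s,sy_s)$. Then
\[
\dist(q_s,Z^{i-1})\geq C^{-1}s
\]
for some $C$. Otherwise a sequence of points $(s',x')\in Z^{i-1}$ at distance $o(s)$
from $q_s$ would satisfy $x'/s'\to y_0$, contrary to $y_0\notin S^{i-1}$.

By Whitney's lemma there are bounded vectors $e_s\in T_{q_s}Z^i$ with
$\dd s(e_s)=1$. In particular the fiber of $\cZ^i$ is smooth at $y_s$. Since
$(y_0,\eta)\notin\Lambda$, there are $\kappa>0$ and unit tangent vectors $v_s$ to
this fiber at $y_s$ with $\eta(v_s)\leq-\kappa$. Note that
$(0,v_s)\in T_{q_s}Z^i$.

Extend $(0,v_s)$ and $e_s$ to stratified vector fields $v$ and $e$ on $Z$ with
Lipschitz constants $O(1/s)$. For a small fixed $\delta$, the field
\[
\xi:=v-\frac{\dd s(v)}{\dd s(e)}\,e
\]
is defined on $Z\cap B(q_s,2\delta s)$. It has Lipschitz constant $O(1/s)$, it is
tangent to $Z$, and it satisfies $\dd s(\xi)=0$ and $\xi(q_s)=(0,v_s)$. Define
$\xi_s$ by $\xi(s,sy)=(0,\xi_s(y))$. Then $\xi_s$ is tangent to $Y_s$, its Lipschitz
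constant is $O(1)$, and $|\xi_s(y)-v_s|=O(|y-y_s|)$. It remains to decrease
$\delta$.
\end{proof}

\begin{lem}\label{constr}
The complex $\cB$ is weakly $\CC$-constructible.
\end{lem}

\begin{proof}
By \cite[Theorem~8.5.5]{KS} it suffices to prove $\MS(\cB)\subset\Lambda$ in each
chart. As $\cB$ is supported on $Y_0$, we may take $(y_0,\eta)$ and $\xi_s$ as in
Lemma~\ref{fields}, with $y_0=0$. The values of $\xi_s$ lie in the interior of the
closed convex proper cone
\[
\gamma:=\{v\mid\eta(v)\leq-\kappa|v|/5\}.
\]
For small $\epsilon>0$ and for $y$ with $|y|\ll\epsilon$, put
\[
K:=(y+\gamma)\cap\{\eta\geq-\epsilon\},\qquad
K':=(y+\gamma)\cap\{\eta=-\epsilon\}.
\]
By \cite[Proposition~5.1.1]{KS}, we have $(0,\eta)\notin\MS(\cB)$ if
$\RG(K;\cB)\simeq\RG(K';\cB)$ for all such $y$. By softness, we must show that the
bounded families defined near $K$ and vanishing near $K'$ form an acyclic complex.

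Let $(\omega_s)$ be a closed family of this kind. Choose $y'$ close to $y$ with
$y\in y'+\Int\gamma$. Extending by zero on $\{\eta\leq-\epsilon\}$, we may regard
$\omega_s$ as a closed form on $Y_s\cap(y'+\Int\gamma)$.

Let $\Theta_\tau$ be the flow of $\xi_s$ and set $\tau_0:=4\epsilon/\kappa$. A
trajectory starting near $K$ stays in $B(0,\delta)\cap(y'+\Int\gamma)$ for
$0\leq\tau\leq\tau_0$ and ends in $\{\eta<-\epsilon\}$. The homotopy formula shows
that
\[
u_s:=-\int_0^{\tau_0}\iota_{\xi_s}\Theta_\tau^*\omega_s\,\dd\tau
\]
satisfies $\dd u_s=\omega_s$ near $K$. The formula applies because
$(\tau,z)\mapsto(\tau,\Theta_\tau(z))$ is bi-Lipschitz. The form $u_s$ vanishes near
$K'$. Its norm is $O(1)$, since the maps $\Theta_\tau$ are bi-Lipschitz uniformly in
$s$ and $\tau$.
\end{proof}

From now on we fix a Whitney stratification of $\PP^m$ adapted to $\psi$ and $\cB$.
Let $\cC$ be the abelian category of perverse sheaves that are weakly constructible
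with respect to it.

\subsection{Perversity}

\begin{lem}\label{solve}
Let $\rho$ be a smooth strictly plurisubharmonic function on an open subset of
$\CC^m$ in which $\Omega:=\{\rho<0\}$ is relatively compact. Let $Y$ be a closed
complex submanifold of $\Omega$ of dimension $d$, and $\omega$ a closed $L^2$ form
on $Y$ of degree $j>d$. Then $\omega=\dd u$ for a form $u$ such that
\[
\|u\|_{L^2(Y\cap K)}\leq C_K\|\omega\|_{L^2(Y)}
\]
for every compact $K\subset\Omega$. The constant $C_K$ is independent of $Y$ and
$\omega$.
\end{lem}

\begin{proof}
Let $g_0$ and $g$ be the K\"ahler metrics on $Y$ with potentials $\rho$ and
$\phi:=-\log(-\rho)$. The metric $g_0$ is uniformly equivalent to the Euclidean one.
The gradient of $\phi$ for $g$ is bounded by an absolute constant, and $\phi$ is an
exhaustion. So $g$ is complete, and its K\"ahler form is the differential of a
uniformly bounded $1$-form. By \cite[Theorem~1.4.A]{Gr}, the Laplacian of $g$ on
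$L^2$ forms of degree $j\neq d$ is bounded below by a positive constant depending
only on $d$.

Relative to $g_0$, the Hermitian form $g$ has $d-1$ eigenvalues equal to
$|\rho|^{-1}$. The last one lies between $|\rho|^{-1}$ and $C|\rho|^{-2}$. Hence
\[
|\omega|_g^2\,\dd\mathrm{vol}_g\leq
C|\rho|^{\,j-d-1}|\omega|^2_{g_0}\,\dd\mathrm{vol}_{g_0}.
\]
As $j>d$, the $g$-norm of $\omega$ is at most a constant times its Euclidean norm.
We take $u:=\dd^*\Delta_g^{-1}\omega$ and note that $g$ and $g_0$ are uniformly
equivalent on $K$.
\end{proof}

\begin{lem}\label{perv}
The complex $\cB[d]$ belongs to $\cC$, and $\cB[d]\to\cA[d]$ is a monomorphism.
\end{lem}

\begin{proof}
Set $\cQ:=\cA/\cB$. By \eqref{A} the complex $\cA[d]$ is perverse. By the long exact
sequence of perverse cohomology, it suffices to prove
$\cB[d]\in{}^pD^{\leq0}$ and $\cQ[d]\in{}^pD^{\geq0}$.

Let $i_S\colon S\hookrightarrow\PP^m$ be a stratum of dimension $e$ and $y\in S$.
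Choose coordinates centered at $y$ with $S=\{z_{e+1}=\dots=z_m=0\}$. For a small
$a>0$, consider the strictly plurisubharmonic function
\[
\rho:=\sum_{i\leq e}(\log|z_i/a|)^2+\sum_{i>e}|z_i|^2.
\]
Its zero set $T$ is a real $e$-dimensional torus inside a polydisc of $S$. Locally
constant complexes on that polydisc are constant, so
\begin{align}
H^\bullet(T;\cB)&\simeq H^\bullet(T;\CC)\otimes H^\bullet(\cB_y),\label{t1}\\
H^\bullet_T(\PP^m;\cQ)&\simeq
H^{\bullet-e}(T;\CC)\otimes H^\bullet((i_S^!\cQ)_y).\label{t2}
\end{align}
The sets $\Omega_\delta:=\{\rho<\delta\}$ form a basis of neighborhoods of $T$.
Lemma~\ref{solve} gives $H^j(T;\cB)=0$ for $j>d$. By \eqref{t1} we get
$H^j(\cB_y)=0$ for $j>d-e$, which is the required condition on $\cB$.

By \eqref{t2}, the condition on $\cQ$ follows if $H^j_T(\PP^m;\cQ)=0$ for $j<d$. By
\cite[Lemma~8.4.7]{KS}, this group maps isomorphically to
$H^j_c(\Omega_\delta;\cQ)$ for all small $\delta$. So it is enough to show that
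\[
H^j_c(\Omega_\delta;\cQ)\longrightarrow H^j_c(\Omega_{2\delta};\cQ)
\]
is zero for $j<d$. A class on the left is given by $j$-forms $v_s$, supported in a
fixed compact set $K\subset\Omega_\delta$, with $\|\dd v_s\|=O(1)$.

Let $\alpha$ be a smooth form of degree $2d-j-1$ on $Y_s$. Since $2d-j>d$,
Lemma~\ref{solve} gives $\beta$ with $\dd\beta=\dd\alpha$ on $Y_s\cap\Omega_\delta$,
and
\[
\Bigl|\int v_s\wedge\dd\alpha\Bigr|=\Bigl|\int\dd v_s\wedge\beta\Bigr|
\leq C_K\|\dd v_s\|\,\|\dd\alpha\|_{L^2(Y_s\cap\Omega_\delta)}.
\]
By the Hahn--Banach theorem there is a $j$-form $u_s$ on $Y_s\cap\Omega_\delta$ with
$\|u_s\|=O(1)$ such that $\int u_s\wedge\dd\alpha=\int v_s\wedge\dd\alpha$ for all
$\alpha$. Its extension by zero satisfies $\dd u_s=\dd v_s$ on $Y_s$.

Thus $(u_s)\in\Gamma_c(\Omega_{2\delta};\cB)$, and $(v_s-u_s)$ is a cocycle of
$\Gamma_c(\Omega_{2\delta};\cA)$. This cocycle is exact by Artin's vanishing theorem,
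because $\Omega_{2\delta}$ is Stein and $j<d$. Hence the class of $(v_s)$ vanishes in
$H^j_c(\Omega_{2\delta};\cQ)$.
\end{proof}

\subsection{Comparison with the monodromy filtration}

Let $D\subset\PP^m$ be a general hypersurface of even degree $2\nu$. It is
transversal to all strata, and to $Y_s$ for all small $s\neq0$. Let
$\pi\colon X'\to\PP^m$ be the double cover branched along $D$. On the affine variety
$X^\circ:=\PP^m\setminus D$ we have $\pi_*\CC=\CC\oplus\cL$, where $\cL$ is a local
system of rank one. For $P\in\cC$ set
\[
\Phi(P):=H^0(X^\circ;P\otimes\cL).
\]

\begin{lem}\label{functor}
The functor $\Phi$ is exact, and $H^0_c(X^\circ;P\otimes\cL)\simeq\Phi(P)$. If $\nu$
is large, then any subobjects $P_1\subsetneq P_2$ of $\psi[d]\otimes\KK$ satisfy
$\Phi(P_1)\neq\Phi(P_2)$.
\end{lem}

\begin{proof}
Locally along $D$ the stratification is a product with a disc transversal to $D$,
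and the monodromy of $\cL$ around $D$ is $-1$. So the extension of $P\otimes\cL$ by
zero agrees with its derived direct image on $\PP^m$. Therefore
$H^\bullet_c(X^\circ;P\otimes\cL)\simeq H^\bullet(X^\circ;P\otimes\cL)$. By Artin's
vanishing theorem \cite[Theorem~10.3.8]{KS}, these groups are concentrated in degree
$0$. This proves the first assertion.

Let $P$ be one of the finitely many simple constituents of $\psi[d]$. Let $c_*(P)$
be the Chern--Schwartz--MacPherson class of its stalkwise Euler characteristic, and
$h$ the hyperplane class. The formula for a transversal hypersurface
\cite[Corollary~0.1]{Sc1} gives
\[
\dim\Phi(P)=\chi(X^\circ;P)=\int_{\PP^m}(1+2\nu h)^{-1}\cap c_*(P).
\]
The top dimensional part of $c_*(P)$ is a non-zero multiple of the class of the
support of $P$. So the right hand side is a non-zero polynomial in $\nu$, and
$\Phi(P)\neq0$ for large $\nu$.

Let $\mu$ be the direct sum over all strata of the normal Morse group functors. It
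is exact and faithful on $\cC$, and
$\mu(\psi[d]\otimes\KK)=\mu(\psi[d])\otimes\KK$. If $P_1\subsetneq P_2$, choose an
element of $\mu(P_2)\setminus\mu(P_1)$. It lies in $\mu(\psi[d])\otimes E$ for some
finite dimensional $E\subset\KK$. Then $P_1$ and $P_2$ have different intersections
with $\psi[d]\otimes E$. Hence $P_2/P_1$ contains a non-zero subquotient of
$\psi[d]\otimes E$, and so it contains a simple constituent of $\psi[d]$. It follows
that $\Phi(P_2/P_1)\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lattice}]
By Lemma~\ref{perv}, both $\cB[d]$ and $\cP$ are subobjects of $\psi[d]\otimes\KK$.
Put $H:=\Phi(\psi[d])$. Applying Lemma~\ref{functor} to their intersection and their
sum, we see that it suffices to prove $\Phi(\cB[d])=\Phi(\cP)$ inside $H\otimes\KK$.
An exact functor preserves monodromy filtrations. Thus
\[
\Phi(\cP)=\sum_lM_lH\otimes\KK_l,
\]
where $M_\bullet H$ is the monodromy filtration of $N$ on $H$ centered at $0$.

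The inverse image of $\cY$ in $X'\times\CC$ is a degeneration with compact fibers
$Y'_s$. Let $\psi'$, $\cA'$, $\cB'$ be the corresponding complexes, and set
$H':=H^d(X';\psi')=H^d(Y'_s;\CC)$. The image of $H^d(X';\cB')$ in
$H^d(X';\cA')=H'\otimes\KK$ consists of the families of classes whose harmonic
representatives have bounded norm, that is, whose Hodge norms are bounded.

By Schmid's theorem \cite[Theorem~6.6]{Sch}, a flat class in $M_lH'$ has Hodge norm
$O(L^{l/2})$. Apply this to a basis adapted to $M_\bullet H'$ and to the dual basis
of the dual variation. It follows that a family is bounded if and only if its
coefficient on each basis vector of level $l$ is $O(L^{-l/2})$. Hence
\begin{equation}\label{schmid}
\mathrm{Im}\bigl(H^d(X';\cB')\to H'\otimes\KK\bigr)=\sum_lM_lH'\otimes\KK_l.
\end{equation}

Over $X^\circ$ the map $\pi$ is locally biholomorphic. So
$\pi_*\cB'=\cB\oplus(\cB\otimes\cL)$ there, and likewise for $\cA'$ and $\psi'$.
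Extension by zero and restriction give maps
\[
H^d_c(X^\circ;\psi\otimes\cL)\longrightarrow H'\xrightarrow{\ p\ }H
\]
commuting with $N$. Their composite is bijective by Lemma~\ref{functor}. Thus $p$ is
the projection onto a direct summand stable under $N$, and $p(M_lH')=M_lH$. The same
argument shows that $H^d(X';\cB')\to\Phi(\cB[d])$ is surjective. Applying $p$ to
\eqref{schmid}, we obtain $\Phi(\cB[d])=\sum_lM_lH\otimes\KK_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Choose $b$ with $M_{-b-1}\psi=0$ and $M_b\psi=\psi$. Let $E_b:=\KK_b$, and for
$-b\leq l<b$ let $E_l$ be a complement of $\KK_{l+1}$ in $\KK_l$. Then
$\cP=\bigoplus_lM_l\psi[d]\otimes E_l$. Cohomology over a compact set commutes with
direct sums, so Proposition~\ref{lattice} gives
\begin{equation}\label{image}
\mathrm{Im}\bigl(H^j(K;\cB)\to H^j(K;\psi)\otimes\KK\bigr)
=\bigoplus_lM_lH^j(K;\psi)\otimes E_l=\bigoplus_i c_i\otimes\KK_{l_i}.
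\end{equation}
In particular each $L^{-l_i/2}c_i$ has bounded representatives on a neighborhood of
$K$. This gives the upper bound.

Suppose that the lower bound fails on $U$. Then along a sequence $s\to+0$ there are
coefficients $\alpha_i(s)$ such that
\[
\Bigl\|\sum_i\alpha_i(s)c_i\Bigr\|_{Y_s\cap U}\leq1,\qquad
\sum_i|\alpha_i(s)|^2L^{l_i}\to\infty.
\]
Set $\alpha_i(s):=0$ for all other $s$. Then $\sum_ic_i\otimes\alpha_i$ lies in the
left hand side of \eqref{image} but not in the right hand side. This is a
contradiction.
\end{proof}

\section{Main theorem}

Let $f$ be any non-constant polynomial with $f(0)=0$, and set $d:=n-1$. Fix an
integer $k>k_0$, where $k_0$ is given by Lemma~\ref{trans}. By \eqref{small}, for
$a>0$ and small $r>0$ we can identify $H^j(F(ar,r^k);\CC)$ with $H^j(F_{f,0};\CC)$.

\begin{thm}\label{main}
Choose a basis $(c_i)$ of $H^j(F_{f,0};\CC)$ and integers $w_i$ such that the $c_i$
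with $w_i\leq w$ span $W_w$ for each $w$. Then for every $a>0$ we have
\[
\Bigl\|\sum_i\alpha_ic_i\Bigr\|^2_{F(ar,r^k)}\asymp
r^{2(n-1-j)}\sum_i|\alpha_i|^2\,|\log r|^{\,w_i-j}\qquad(r\to+0),
\]
uniformly in the coefficients $\alpha_i\in\CC$.
\end{thm}

Let $\cY$ be the degeneration in $\CC^n$ whose fibers over $s\neq0$ are
\[
Y_s:=\{y\in\CC^n\mid f(sy)=s^k\},
\]
and let $\psi$ be its nearby cycle complex. The set $Y_0$ is the tangent cone of $V$.
The proof of Theorem~\ref{main} rests on the following description of the weights
by the monodromy of $\psi$.

\begin{prop}\label{cone}
\begin{enumerate}
\item[(i)] For every $a>0$, restriction is an isomorphism
$H^j(\ov{B}(0,a);\psi)\simeq H^j(\{0\};\psi)$ which identifies the filtrations
$M_\bullet$.
\item[(ii)] Pull-back by $y\mapsto sy$ is an isomorphism
$H^j(F_{f,0};\CC)\simeq H^j(\{0\};\psi)$ which maps $W_{j+l}$ onto $M_l$ for every
$l$.
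\end{enumerate}
\end{prop}

\begin{proof}
Let $y\in Y_s$ lie in a fixed compact subset of $\CC^n\setminus\{0\}$. For small
complex $s\neq0$, the point $x=sy$ satisfies $0<|f(x)|\leq|x|^{k_0}$. By
Lemma~\ref{trans}, the projection of $y$ to $T_yY_s$ has length at least $|y|/2$.
So by (N2) the differential of $|y|^2$ avoids $\MS(\psi)$ at every $y\neq0$.

The microsupport of any perverse subquotient $P$ of $\psi[d]$ is contained in
$\MS(\psi)$. The microlocal Morse lemma \cite[Corollary~5.4.19]{KS} therefore gives
\begin{equation}\label{retract}
\RG(\CC^n;P)\simeq\RG(\ov{B}(0,a);P)\simeq P_0.
\end{equation}
Taking $P=M_l\psi[d]$ proves (i).

We next compare $M_\bullet$ with the weight filtration on the stalk $H^j(\psi)_0$.
By (N1), the complex $M_l\psi$ has weights $\leq l$ and $\psi/M_l\psi$ has weights
$>l$. Taking a stalk preserves upper bounds on weights, and taking global
cohomology preserves lower bounds \cite[Section~4.5]{MHM}. Thus $H^j(M_l\psi)_0$ has
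weights $\leq j+l$. By \eqref{retract}, the mixed Hodge structure
\[
H^j(\psi/M_l\psi)_0\simeq H^j(\CC^n;\psi/M_l\psi)
\]
has weights $>j+l$. The exact sequence
\[
H^j(M_l\psi)_0\longrightarrow H^j(\psi)_0\longrightarrow H^j(\psi/M_l\psi)_0
\]
now shows that $M_lH^j(\{0\};\psi)=W_{j+l}H^j(\psi)_0$.

Finally, let $Z:=\{(s,x)\mid f(x)=s^k\}$, and let $\beta\colon\widetilde{Z}\to Z$ be
the blow-up of the origin. The variety $\cY$ is its chart $x=sy$. The map $\beta$ is
proper and is an isomorphism over $s\neq0$. So (N1) gives morphisms of mixed Hodge
structures
\[
H^j(F_{f,0};\CC)\simeq H^j(\psi_s\CC_Z)_0\simeq
H^j(\beta^{-1}(0);\psi_s\CC_{\widetilde{Z}})\longrightarrow H^j(\psi)_0.
\]
Topologically, their composite is the restriction from $F(r_0,s^k)$ to $F(as,s^k)$
for $0<s\ll a\ll1$. It is bijective by \eqref{small}. Hence it identifies the weight
filtrations, and (ii) follows.
\end{proof}

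\begin{proof}[Proof of Theorem~\ref{main}]
The map $y\mapsto ry$ is a homothety from $Y_r\cap B(0,a)$ onto $F(ar,r^k)$.
For a class $c$ of degree $j$ we therefore have
\[
\|c\|^2_{F(ar,r^k)}=r^{2d-2j}\,\|c\|^2_{Y_r\cap B(0,a)}.
\]
By Proposition~\ref{cone}, Theorem~\ref{local} applies to the basis $(c_i)$ with
$l_i=w_i-j$, both for $K=\ov{B}(0,a)$ and for $K=\{0\}$. The norm of a class does not
increase under restriction to an open subset. So the first choice of $K$ gives the
upper bound on $Y_r\cap B(0,a)$, and the second gives the lower bound.
\end{proof}

\section{Applications}

\begin{cor}\label{lip}
Let $f$ and $g$ be non-constant polynomials vanishing at $0$, and let
$h\colon(\CC^n,0)\to(\CC^n,0)$ be a bi-Lipschitz homeomorphism germ with
$g\circ h=f$. Then for all $j$, $w$ and $\lambda$ we have
\[
h^*W_wH^j(F_{g,0};\CC)_\lambda=W_wH^j(F_{f,0};\CC)_\lambda.
\]
\end{cor}

\begin{proof}
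Take $k$ large enough for both polynomials, and let $a$ be a Lipschitz constant of
$h$. Then $h$ maps $B(0,r)\cap f^{-1}(r^k)$ onto an open subset of
$B(0,ar)\cap g^{-1}(r^k)$, with bi-Lipschitz constants independent of $r$. Pull-back
by such a map commutes with $\dd$ and increases $L^2$ norms by at most a constant
factor. By Theorem~\ref{main} we get $h^*W_w\subset W_w$. The same holds for $h^{-1}$,
and $h^*$ commutes with the monodromy.
\end{proof}

In particular, the specializations $E_\lambda(F_{f,0};u,u)$ of the equivariant
Hodge--Deligne polynomials are invariant under bi-Lipschitz right equivalence. For
non-degenerate $f$ they are computed from the Newton polyhedron in
\cite[Section~3.3]{TS}.

We now turn to the Jordan normal form in degree $d=n-1$. Put
\[
H:=H^d(F_{f,0};\CC),\qquad H_c:=H^d_c(F_{f,0};\CC),\qquad
h_{w,\lambda}:=\dim\GR^W_wH_\lambda.
\]
The norm $\|\cdot\|_{F(r,r^k)}$ on $H_\lambda$ is Hermitian. Let $G_\lambda(r)$ be
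the Gram determinant of a fixed basis for this norm.

\begin{cor}\label{crit}
For any $f$ and $\lambda$ we have
\[
G_\lambda(r)\asymp|\log r|^{e_\lambda},\qquad
e_\lambda:=\sum_w(w-d)\,h_{w,\lambda}\geq0.
\]
Moreover, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] The filtration $W_\bullet$ on $H_\lambda$ is the monodromy filtration
centered at $d$.
\item[(b)] The determinant $G_\lambda(r)$ is bounded as $r\to+0$.
\item[(c)] The natural map $H_{c,\lambda}\to H_\lambda$ is bijective.
\end{enumerate}
\end{cor}

\begin{proof}
The asymptotic formula follows from Theorem~\ref{main}. Let $P:=\psi_f(\CC_{\CC^n})[d]$,
and let $i$ be the inclusion of the origin. Then $H_c=H^0i^!P$ and $H=H^0i^*P$. We have
a monomorphism and an epimorphism of mixed Hodge modules
\[
i_*H_c\longrightarrow P\longrightarrow i_*H,
\]
which commute with the monodromy and are exchanged by the self-duality of $P$.

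Let $i_*R$ be the summand of $\GR^WP$ with strict support $\{0\}$. Then
$\GR^WH_c\subset R$, and $\GR^WH=R/R'$ for a graded Hodge substructure $R'$ stable
under $N$. The self-duality induces a pairing $S$ on $R$ for which
$\GR^WH_c=R'^{\perp}$. The maps $N^l\colon R_{d+l}\to R_{d-l}$ are bijective, and
$\pm S(\cdot,N^l\cdot)$ polarizes the primitive part of $R_{d+l}$
\cite[Section~5.2]{MHP}.

It follows that
\begin{equation}\label{half}
N^l\colon\GR^W_{d+l}H_\lambda\longrightarrow\GR^W_{d-l}H_\lambda
\end{equation}
is surjective for every $l>0$. So
$e_\lambda=\sum_{l>0}l\,(h_{d+l,\lambda}-h_{d-l,\lambda})$ is non-negative, and it
vanishes exactly when all the maps \eqref{half} are bijective. This proves that (a)
and (b) are equivalent.

The map $N^l$ is injective on $\GR^W_{d+l}H_c\subset R_{d+l}$, so (c) implies (a).
Conversely, assume (a). By conjugation it holds for $\ov{\lambda}$ as well, and we
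restrict to the real sub-objects with eigenvalues $\lambda$ and $\ov{\lambda}$. The
maps $N^l\colon R'_{d+l}\to R'_{d-l}$ are then bijective. The primitive parts of $R'$
are Hodge substructures of those of $R$, so $S$ is non-degenerate on $R'$. Hence
$R'^{\perp}\to R/R'$ is bijective, which gives (c).
\end{proof}

When these conditions hold, the number of Jordan blocks of size $l+1$ for the
eigenvalue $\lambda$ is $h_{d+l,\lambda}-h_{d+l+2,\lambda}$. By Theorem~\ref{main},
it can then be read off from the growth exponents of the norm. If $f$ is
non-degenerate and $\lambda\notin R_f$, condition (c) follows from
\cite[Proposition~4.3]{TS}, and (a) is the conclusion of \cite[Theorem~1.3]{TS}.

\end{document}
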